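\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=2cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\spl}{sp}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{Th}{Theorem}
\newtheorem*{Thbis}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Alg}{ALGORITHM}
\newtheorem{Rk}{Remark}

\title{\textsc{The Critical Window of Percolation on Uniform Triangulations of High Genus}}
\author{Claude}
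\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bernoulli site percolation on a uniform triangulation with $2n$ faces and genus proportional to $n$. We prove that its critical behaviour is that of the Erd\H{o}s--R\'enyi random graph. In a window of width $n^{-1/3}$ around an explicit threshold, the sizes of the largest clusters divided by $n^{2/3}$, together with the first Betti numbers of their hulls, converge to Aldous' marked excursions of a Brownian motion with parabolic drift. The main tool is an explicit description of the peeling process in high genus, valid for an almost linear number of steps.
\end{abstract}

\section{Introduction}

This paper describes the large clusters of critical site percolation on uniform triangulations whose genus is proportional to their size.

On planar triangulations, critical clusters are well understood. Angel~\cite{Ang} showed that the threshold is $1/2$ by exploring the map one triangle at a time, a procedure known as \textit{peeling}. When this exploration follows an interface, the numbers of black and white boundary vertices are driven by random walks attracted to a $3/2$-stable law. These walks give the critical exponents of the half-plane~\cite{AC}, and Richier~\cite{Ric} used them to construct its incipient infinite cluster and to code it by looptrees. We refer to~\cite{CK,BCM} for large clusters in the plane and in the sphere.

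Much less is known in high genus. Budzinski \& Louf~\cite{BL} proved that the local limit is one of the hyperbolic triangulations of~\cite{Cur,Bud}. Lions~\cite{Lio1} obtained their half-planar versions~\cite{AR} as local limits near a long boundary, and distances are studied in~\cite{BCL,Lio2}. The closest work on percolation is that of Ray~\cite{Ray}, who computed the thresholds of the loopless hyperbolic half-planes. To our knowledge, critical percolation on the finite triangulations has not been treated. Local limits do not suffice for this purpose. A large critical cluster turns out to have about $n^{2/3}$ vertices. While it is explored, the boundary of the revealed region meets itself about $n^{1/3}$ times through the handles of the surface, and the size of the cluster is decided by corrections of order $n^{-1/3}$ to the peeling probabilities.

\medskip

Let $T_{n,g}$ be a uniform triangulation of genus $g$ with $2n$ faces, where $g/n\to\theta\in(0,1/2)$. Define $p_c=p_c(\theta)\in(0,1/2)$ by
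\begin{equation}\label{eq:pc}
1-2\theta=\frac{6p_c(1-p_c)}{(1-2p_c)\bigl(1+8p_c(1-p_c)\bigr)}\,\log\frac{1-p_c}{p_c}.
\end{equation}
Let $\C_1,\C_2,\ldots$ be the black clusters in decreasing order of size, at parameter $p_c(g/n)+\lambda c_1n^{-1/3}$. Theorem~\ref{thm:window} states that
\[
\left(\frac{|\C_i|}{c_2n^{2/3}},\ \spl(\C_i)\right)_{i\geq1}\ \underset{n\to\infty}{\Longrightarrow}\ \bigl(\gamma^\lambda_i,N^\lambda_i\bigr)_{i\geq1},
\]
where $c_1$ and $c_2$ depend only on $\theta$, and $\spl(\C)$ is the first Betti number of the hull of $\C$. The right-hand side is the limit found by Aldous~\cite{Ald} for the sizes and surpluses of the components of the critical Erd\H{o}s--R\'enyi graph. Such mean-field behaviour is known for several locally tree-like models, for instance random regular graphs~\cite{NP}. Here the local limit is a triangulation of the plane, and the cycles that the hull does not fill are created by the genus.

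The proof has two parts. In Theorem~\ref{thm:peeling} we show that, for $o(n/\log^4n)$ steps, peeling is governed by an explicit Markov chain whose transitions may change the topology of the unexplored region. To this end we express the number of triangulations with holes in terms of intersection numbers, by Kontsevich's identity~\cite{Kon}. The link between maps with simple disjoint boundaries and Kontsevich's graphs appears in~\cite{BCG}. We then remove the zero indices as Itzykson \& Zuber do~\cite{IZ}, and apply the uniform asymptotics of Guo, Yang \& Zagier~\cite{GYZ}, which extend those of Aggarwal~\cite{Agg}. Uniform estimates of this kind have recently been used for Weil--Petersson volumes as well~\cite{Wang}.

In the second part, we adapt the interface exploration of~\cite{Ang,Ric} to a surface with handles and analyse it by the method of~\cite{Ald}. The key fact is that after $t$ steps, the drift of the number of black boundary vertices has decreased by $t/(3n)$, whatever the value of $\theta$.

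\section{Definitions and results}

\noindent\textbf{Notation.} We write $(x)_d:=x(x+1)\cdots(x+d-1)$, $x_+:=\max(x,0)$ and
\[
\Lambda:=\lfloor\log^2n\rfloor .
\]
The letters $c,C$ denote positive constants that do not depend on $n$. An event holds \textit{with high probability} (w.h.p.) if its probability tends to $1$, and \textit{with overwhelming probability} if its probability is $1-O(n^{-10})$.

\subsection{Random triangulations and percolation}

\noindent\textbf{Triangulations.} A triangulation is a connected oriented surface obtained by gluing in pairs the sides of finitely many triangles. Loops and multiple edges are allowed. It is rooted if an oriented edge is distinguished. We let $T_{n,g}$ be uniform among rooted triangulations of genus $g$ with $2n$ faces. It has $n+2-2g$ vertices.

If some sides are left unglued, we get a triangulation whose boundary is a union of disjoint simple cycles, called \textit{holes}. The holes are labelled and each has a distinguished edge. The \textit{type} $\s=(g,v;\ell_1,\ldots,\ell_k)$ records the genus, the number of inner vertices and the lengths of the holes. We let $\tau(\s)$ be the number of triangulations of type $\s$, and set
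\[
\x(\s):=(\chi,v,L),\qquad \chi:=2g+k,\qquad L:=\ell_1+\cdots+\ell_k .
\]
A hole is \textit{long} if its length exceeds $\Lambda$, and \textit{short} otherwise.

Given an oriented edge starting at an inner vertex $x$, we may open it into a $2$-gon and draw in it a loop at $x$, which bounds a new hole of length $1$. This \textit{root transformation} is a bijection. In the dual graph, it attaches a leaf to one side of an edge. It does not change the adjacency between distinct vertices. In particular, we regard $T_{n,g}$ as a uniform triangulation of type $(g,n+1-2g;1)$.

A \textit{disc} is a triangulation of genus $0$ with one hole. A single edge counts as a disc of perimeter $2$. Let $Z_\ell(a):=\sum_u\tau(0,u;\ell)a^u$. By Krikun's formula (\cite{Kri}, see also~\cite[Section 2.2]{Lio1}), if $1<R\leq3$, $a=(R-1)/(8R^{3/2})$ and $0<|x|<1/(4R)$, then
\begin{equation}\label{eq:krikun}
1-\frac ax-2\sum_{j\geq0}Z_{j+1}(a)x^j=\Bigl(\frac1{\sqrt R}-\frac ax\Bigr)\sqrt{1-4Rx}.
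\end{equation}
Note that $a$ is an increasing function of $R\in(1,3]$.

\bigskip

\noindent\textbf{Peeling.} Consider a triangulation of type $\s$ with $g\geq1$, and an edge $e$ of a hole of length $\ell$. To \textit{peel} $e$ is to reveal and remove the triangle incident to it. We single out three kinds of steps.
\begin{enumerate}
\item \textit{Vertex step.} The third vertex of the triangle is an inner vertex. The length of the hole becomes $\ell+1$, and $\x$ changes by $(0,-1,1)$.
\item \textit{Disc step.} The triangle cuts off, on the left or on the right of $e$, a disc with perimeter $j+1$ and $u$ inner vertices, where $0\leq j<\ell$. We reveal and remove this disc too. The hole loses $j$ consecutive vertices, starting with the left (resp.\ right) endpoint of $e$, and $\x$ changes by $(0,-u,-j)$.
\item \textit{Junction.} The third vertex, called the \textit{target}, is one of the $L$ boundary vertices, and what remains is connected. The target is duplicated. If it lies on another hole, the two holes \textit{merge}. Otherwise the hole \textit{splits} in two and the genus decreases by one. In both cases $\x$ changes by $(-1,0,1)$.
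\end{enumerate}
In the remaining case, the triangle disconnects the surface into two pieces that are not discs. Our results will show that this is unlikely.

A \textit{trajectory} is a sequence of steps of the three kinds above, the peeled edge being chosen each time as a function of the past. We denote by $\Pb$ the law of the peeling of a uniform triangulation of type $\s_0$. Given a trajectory with successive types $\s_0,\ldots,\s_t$, the unexplored part is uniform of type $\s_t$, and the trajectory has probability
\begin{equation}\label{eq:P}
\tau(\s_t)/\tau(\s_0).
\end{equation}

\bigskip

\noindent\textbf{Percolation.} Given the triangulation, its vertices are independently black with probability $p$ and white otherwise. Probabilities refer to the joint law of the map and of its colouring. A \textit{cluster} $\C$ is a connected component of the subgraph induced by the black vertices, and $|\C|$ is its number of vertices. The \textit{faces} of $\C$ are the components of its complement in the surface. The \textit{hull} of $\C$ is the union of $\C$ and of its faces that are topological discs. The \textit{surplus} $\spl(\C)$ is the first Betti number of the hull.

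\subsection{Statement of the results}

For $z\in(0,1)$, let
\begin{equation}\label{eq:Kpsi}
\begin{split}
K(z)&:=\sum_{d\geq0}\frac{z^d}{2d+1}=\frac{\artanh\sqrt z}{\sqrt z},\\
\psi(z)&:=\frac1{K(z)}\sum_{d\geq0}\frac{(d-1)_+\,z^d}{2d+1}=\frac{3-2z}{2(1-z)K(z)}-\frac32 .
\end{split}
\end{equation}
The function $\psi$ is the mean of $(d-1)_+$ in an exponential family, and is an increasing diffeomorphism from $(0,1)$ onto $(0,\infty)$. Equation \eqref{eq:pc} can be rewritten as
\begin{equation}\label{eq:pcbis}
3\theta=(1-2\theta)\,\psi\bigl((1-2p_c)^2\bigr),
\end{equation}
so that it has a unique solution $p_c(\theta)\in(0,1/2)$.

\bigskip

\noindent\textbf{The critical window.} For $\theta\in(0,1/2)$ and $p_c=p_c(\theta)$, set
\[
\alpha:=\frac1{\sqrt{1+8p_c(1-p_c)}},\qquad \sigma^2:=\frac{2\alpha p_c(1-p_c)}{1-2p_c},\qquad c_1:=\frac1\alpha\Bigl(\frac{\sigma^2}3\Bigr)^{1/3},\qquad c_2:=\m\,(3\sigma)^{2/3},
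\]
where $\m\in(0,\infty)$ is given by the series \eqref{eq:m} below.

Let $\beta$ be a standard Brownian motion and, for $\lambda\in\mathbb R$, let
\[
\beta^\lambda_s:=\beta_s+\lambda s-\frac{s^2}2,\qquad X_s:=\beta^\lambda_s-\min_{[0,s]}\beta^\lambda .
\]
Given $X$, throw marks on $[0,\infty)$ according to a Poisson process of intensity $X_s\,\mathrm ds$. By~\cite{Ald}, the excursions of $X$ away from $0$ can be ranked by decreasing length. We let $\gamma_i^\lambda$ be the length of the $i$-th one, and $N_i^\lambda$ its number of marks.

\begin{Th}\label{thm:window}
Let $g_n/n\to\theta\in(0,1/2)$ and $\lambda\in\mathbb R$. Let $\C_1,\C_2,\ldots$ be the clusters, in decreasing order of size, of site percolation on $T_{n,g_n}$ with parameter
\[
p_n=p_c(g_n/n)+(\lambda+o(1))\,c_1n^{-1/3}.
\]
Then, in the sense of finite-dimensional distributions,
\[
\left(\frac{|\C_i|}{c_2n^{2/3}},\ \spl(\C_i)\right)_{i\geq1}\ \underset{n\to\infty}{\Longrightarrow}\ \bigl(\gamma^\lambda_i,N^\lambda_i\bigr)_{i\geq1}.
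\]
\end{Th}

\begin{Rk}
The variable $\gamma_1^\lambda$ tends in probability to $0$ as $\lambda\to-\infty$, and to $\infty$ as $\lambda\to+\infty$. By monotonicity, $n^{-2/3}|\C_1|$ therefore tends in probability to $0$ if $n^{1/3}(p_n-p_c(g_n/n))\to-\infty$, and to $\infty$ if this quantity tends to $+\infty$. Thus the window has width exactly of order $n^{-1/3}$.
\end{Rk}

\noindent\textbf{The peeling chain.} To $\x=(\chi,v,L)$ with $\chi,v>0$ and $L\geq0$, we associate the unique $z\in(0,1)$ such that
\begin{equation}\label{eq:z}
\frac32\chi=v\,\psi(z)+\frac{Lz}{1-z},
\end{equation}
as well as $\kappa:=v/K(z)$ and
\begin{equation}\label{eq:param}
R:=\frac{(3-2z)\kappa+2L}{\kappa+2L},\qquad a:=\frac{R-1}{8R^{3/2}},\qquad b:=\frac{4R}{1-z},\qquad \rho:=\frac{2\sqrt z}{\sqrt R\,(\kappa+2L)}.
\end{equation}
Note that $1<R<3$. We also set
\begin{equation}\label{eq:h}
q_j:=b^{-j}Z_{j+1}(a),\qquad h_\ell=h_\ell(z):=\sqrt z\,\sum_{i=0}^{\ell-1}\binom{2i}i\Bigl(\frac{1-z}4\Bigr)^i .
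\end{equation}
The sequence $h_\ell$ increases from $h_1=\sqrt z$ to $1$, and converges exponentially fast.

\begin{Def}\label{def:Q}
Under $\Qb$, when the current type is $\s$ and the peeled hole has length $\ell$, the next step is drawn as follows, all parameters being evaluated at $\x(\s)$.
\begin{itemize}
\item The vertex step has probability $ab\,h_{\ell+1}/h_\ell$.
\item On each side, each disc with perimeter $j+1\leq\ell$ and $u$ inner vertices is cut off with probability $a^ub^{-j}h_{\ell-j}/h_\ell$.
\item Each of the $L$ junctions has probability $\rho/h_\ell$.
\end{itemize}
A step is \textit{admissible} if all holes other than the peeled one are long, if $j+u\leq\Lambda$ in the case of a disc step, and if both new holes are long in the case of a split. The chain is stopped at the first step that is not admissible.
\end{Def}

These probabilities add up to exactly one (Lemma~\ref{lem:sum}). Setting formally $L=0$ gives back the peeling process of the hyperbolic triangulations of~\cite{Bud}.

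\begin{Th}\label{thm:peeling}
Fix $\varepsilon>0$. Uniformly over initial types with $\varepsilon n\leq g,v\leq n/\varepsilon$ and $L\leq n/\varepsilon$, and over trajectories $\omega$ made of $t\leq n/\Lambda^2$ admissible steps,
\[
\Pb(\omega)=\left(1+O\Bigl(n^{-2/5}+\frac{t\Lambda^2}n\Bigr)\right)\Qb(\omega).
\]
\end{Th}

\begin{Rk}\label{rk:transfer}
Since $\Pb$ and $\Qb$ both have mass one, the total variation distance between the laws of the first $t$ steps is at most $O(n^{-2/5}+t\Lambda^2/n)$ plus the $\Qb$-probability that one of these steps is not admissible. The same holds if the revealed vertices are coloured independently and the choice of the peeled edge depends on their colours, because the colours contribute the same factor to $\Pb$ and $\Qb$.
\end{Rk}

\section{Enumeration of triangulations with holes}

In this section, $\s=(g,v;\ell_1,\ldots,\ell_k)$ is a type with $g,k\geq1$. We treat inner vertices as holes of length zero: we let $m:=v+k$, $\ell_i:=0$ for $k<i\leq m$, and
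\[
x_i:=\ell_i+\tfrac12,\qquad E:=\tfrac32(\chi+v)+L,\qquad E':=\tfrac12(\chi+v)+L .
\]

\subsection{Intersection numbers}

For $\mathbf d\in\Z_+^m$, let $\langle\mathbf d\rangle_g:=\int_{\overline{\mathcal M}_{g,m}}\psi_1^{d_1}\cdots\psi_m^{d_m}$. These numbers are nonnegative, and vanish unless $\sum_id_i=3g-3+m$. We use three facts about them. The first is the string equation: for $g\geq1$, the series $F_g(t_0,t_1,\ldots):=\sum_m\frac1{m!}\sum_{\mathbf d}\langle\mathbf d\rangle_g\prod_it_{d_i}$ satisfies
\begin{equation}\label{eq:string}
\partial_{t_0}F_g=\sum_{d\geq0}t_{d+1}\,\partial_{t_d}F_g .
\end{equation}
The other two are the following.

\begin{Thbis}[Kontsevich~\cite{Kon}]
For $g,m\geq1$,
\[
2^{4g-4+2m}\sum_{\mathbf d}\langle\mathbf d\rangle_g\prod_{i=1}^m\frac{(2d_i-1)!!}{\omega_i^{2d_i+1}}=\sum_G\frac1{|\mathrm{Aut}\,G|}\prod_{e}\frac2{\omega_{i(e)}+\omega_{j(e)}} .
\]
Here $G$ ranges over connected trivalent ribbon graphs of genus $g$ with $m$ labelled faces, and $i(e)$, $j(e)$ are the faces on the two sides of the edge $e$ of $G$.
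\end{Thbis}

\begin{Thbis}[{Guo, Yang \& Zagier~\cite[Theorem 1]{GYZ}}]
As $g\to\infty$, uniformly in $r\geq1$ and in $d_1,\ldots,d_r\geq1$ with $\sum_id_i=3g-3+r$,
\begin{equation}\label{eq:GYZ}
\langle\mathbf d\rangle_g\prod_{i=1}^r(2d_i+1)!!=\Bigl(\frac1\pi+O\Bigl(\frac1g\Bigr)\Bigr)\,\frac{3^{2g-2+r}\,\Gamma(2g-2+r)}{4^g}.
\end{equation}
\end{Thbis}

\begin{Lem}\label{lem:exact}
We have
\[
\tau(\s)=\frac{2^{7g-7+3m}}{v!}\prod_{i=1}^k\ell_i\binom{2\ell_i}{\ell_i}\ \sum_{\mathbf d\in\Z_+^m}\langle\mathbf d\rangle_g\prod_{i=1}^m(x_i)_{d_i}.
\]
\end{Lem}

\begin{proof}
Pass to the dual, representing each boundary edge by a leaf. We obtain a connected ribbon graph of genus $g$ with vertices of degree $1$ or $3$ and with $m$ faces, the $i$-th of which contains $\ell_i$ leaves. If $N$ is the number of such graphs with labelled faces, weighted by $1/|\mathrm{Aut}|$, then $\tau(\s)=N\,\ell_1\cdots\ell_k/v!$.

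Erasing the pendant trees and smoothing the vertices of degree $2$ leaves a trivalent graph $G$. The original graph is recovered by planting a sequence of binary trees along each edge of $G$, each tree on one of the two sides. Give weight $r_i$ to the leaves of face $i$ and put $\omega_i=\sqrt{1-4r_i}$. The trees in face $i$ have generating function $(1-\omega_i)/2$, so an edge between faces $i$ and $j$ has generating function $2/(\omega_i+\omega_j)$. Hence $N$ is the coefficient of $\prod_ir_i^{\ell_i}$ in Kontsevich's identity. We conclude by using
\[
[r^\ell]\,(2d-1)!!\,(1-4r)^{-d-1/2}=2^d\binom{2\ell}\ell\bigl(\ell+\tfrac12\bigr)_d
\]
and $\sum_id_i=3g-3+m$.
\end{proof}

For instance, the formula gives $\tau(1,0;1)=1$ and $\tau(1,1;1)=28$, the numbers of rooted triangulations of the torus with $2$ and $4$ faces. In order to apply \eqref{eq:GYZ}, we must remove the indices equal to zero.

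\begin{Lem}\label{lem:zeros}
For $I\subset\{1,\ldots,m\}$, let $D_I:=3g-3+\sum_{i\in I}(x_i+1)$. Then
\[
\sum_{\mathbf d\in\Z_+^m}\langle\mathbf d\rangle_g\prod_{i=1}^m(x_i)_{d_i}=\sum_{I\neq\emptyset}\frac{D_I\,\Gamma(E-3)}{\Gamma(E'+2g-2+|I|)}\sum_{\mathbf d\in\{1,2,\ldots\}^I}\langle\mathbf d\rangle_g\prod_{i\in I}(x_i)_{d_i}.
\]
\end{Lem}

\begin{proof}
We use the change of variables of~\cite{IZ}. Let $\epsilon_1,\ldots,\epsilon_m$ be commuting variables with $\epsilon_i^2=0$, and let $t_d=\sum_i\epsilon_i(x_i)_d$. The left-hand side is the coefficient of $\epsilon_1\cdots\epsilon_m$ in $F_g$. By \eqref{eq:string}, $F_g$ is constant along the flow
\[
t_d(u):=\sum_{j\geq0}t_{d+j}\frac{u^j}{j!}-u\mathbf 1_{d=0}=\sum_i\epsilon_i(x_i)_d(1-u)^{-x_i-d}-u\mathbf 1_{d=0}.
\]
Take for $u$ the nilpotent solution of $u=\sum_i\epsilon_i(1-u)^{-x_i}$, so that $t_0(u)=0$. By the constraint on $\sum_i d_i$,
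\[
F_g=\sum_{I\neq\emptyset}(1-u)^{-D_I}\sum_{\mathbf d\in\{1,2,\ldots\}^I}\langle\mathbf d\rangle_g\prod_{i\in I}\epsilon_i(x_i)_{d_i}.
\]
Let $q=m-|I|$ and $x=\sum_{i\notin I}x_i$. If $q\geq1$, Lagrange inversion shows that the coefficient of $\prod_{i\notin I}\epsilon_i$ in $(1-u)^{-D_I}$ is
\[
\frac{\mathrm d^{q-1}}{\mathrm du^{q-1}}\Big|_{u=0}D_I(1-u)^{-D_I-1-x}=\frac{D_I\,\Gamma(D_I+x+q)}{\Gamma(D_I+x+1)} .
\]
The last expression is also correct for $q=0$. Finally, $D_I+x+q=E-3$ and $D_I+x+1=E'+2g-2+|I|$.
\end{proof}

\subsection{The saddle point}

For $\ell\geq0$ and $|w|<1$, let
\[
K_\ell(w):=\sum_{d\geq0}\frac{(\ell+\frac12)_d}{(\frac32)_d}w^d=(1-w)^{-\ell}\int_0^1(1-wr^2)^{\ell-1}\mathrm dr,\qquad k_\ell(y,w):=1+\frac{3y}{2w}\bigl(K_\ell(w)-1\bigr).
\]
The second expression for $K_\ell$ is Euler's transformation of the hypergeometric series. Note that $K_0=K$. Since $\sum_{\ell\geq1}2\ell\binom{2\ell}\ell4^{-\ell}x^{\ell-1}=(1-x)^{-3/2}$, we have
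\begin{equation}\label{eq:H}
\sum_{\ell\geq1}x^\ell\,\frac{2\ell}{4^\ell}\binom{2\ell}\ell\int_0^{\sqrt w}(1-r^2)^{\ell-1}\mathrm dr=\frac{x\sqrt w}{(1-x)\sqrt{1-(1-w)x}}=\sum_{\ell\geq1}h_\ell(w)x^\ell .
\end{equation}
Consequently, for $\ell\geq1$,
\begin{equation}\label{eq:htilde}
\ell\binom{2\ell}\ell k_\ell(y,w)=\frac{3y}{4w^{3/2}}\Bigl(\frac4{1-w}\Bigr)^\ell\,\tilde h_\ell(y,w),
\end{equation}
where
\[
\tilde h_\ell(y,w):=h_\ell(w)+2\sqrt w\Bigl(\frac{2w}{3y}-1\Bigr)\ell\binom{2\ell}\ell\Bigl(\frac{1-w}4\Bigr)^\ell .
\]
Given $\x=(\chi,v,L)$, let $z$ be as in \eqref{eq:z}, let $y_*:=2z/3$, and define
\begin{align*}
\varphi(y,w)&:=\chi\log\frac{6y}{w^{3/2}}+E'\log(1-y)+L\log\frac4{1-w}+v\log\bigl(8k_0(y,w)\bigr),\\
\Phi(\x)&:=\varphi(y_*,z)+E\log\frac Ee-E'\log\frac{E'}e-v\log\frac ve .
\end{align*}

\begin{Lem}\label{lem:saddle}
The point $(y_*,z)$ is a critical point of $\varphi$, and
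\[
\partial_\chi\Phi=\log(b/\rho),\qquad\partial_v\Phi=-\log a,\qquad\partial_L\Phi=\log b .
\]
\end{Lem}

\begin{proof}
At $(y_*,z)$ we have $k_0=K(z)$, $y\partial_y\log k_0=1-1/K(z)$ and $w\partial_w\log k_0=\psi(z)$. Thus $\partial_w\varphi=0$ is equation \eqref{eq:z}. By \eqref{eq:Kpsi}, this equation reads $3(1-z)(\chi+v)=(3-2z)\kappa+2Lz$, whence
\[
\chi+v-\kappa=\frac{z(\kappa+2L)}{3(1-z)},\qquad E'=\frac{(3-2z)(\kappa+2L)}{6(1-z)},\qquad E=\frac{R(\kappa+2L)}{2(1-z)}=\frac{R\kappa}{R-1}.
\]
It follows that $y\partial_y\varphi=\chi+v-\kappa-2zE'/(3-2z)=0$, and that $E(1-y_*)/E'=R$. Since the point is critical, we may differentiate $\Phi$ keeping $(y_*,z)$ fixed. We get
\[
e^{\partial_\chi\Phi}=4E\sqrt{R/z},\qquad e^{\partial_v\Phi}=\frac{8E\sqrt R}\kappa,\qquad e^{\partial_L\Phi}=\frac{4R}{1-z},
\]
and these are equal to $b/\rho$, $1/a$ and $b$ respectively.
\end{proof}

\begin{Prop}\label{prp:enum}
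There is a smooth, positive and homogeneous function $\A$ on $\{\chi,v>0,\ L\geq0\}$ with the following property. For every $\varepsilon>0$, uniformly over types with $\varepsilon n\leq\chi,v\leq n/\varepsilon$, $L\leq n/\varepsilon$ and at most one short hole,
\[
\tau(\s)=\bigl(1+O(n^{-2/5})\bigr)\,\A(\x)\,e^{\Phi(\x)}\prod_{i=1}^kh_{\ell_i}(z),\qquad\x=\x(\s).
\]
\end{Prop}

\begin{proof}
We have $k\leq1+L/\Lambda$, so that $g\geq cn$. Moreover, $z$ stays in a compact subset of $(0,1)$.

All the terms in Lemma~\ref{lem:zeros} are nonnegative, so we may insert \eqref{eq:GYZ} into each of them. We write $(2d+1)!!=2^d(\frac32)_d$ and
\[
\frac{\Gamma(2g-2+|I|)}{\Gamma(E'+2g-2+|I|)}=\frac1{\Gamma(E')}\int_0^1y^{2g-3+|I|}(1-y)^{E'-1}\mathrm dy .
\]
The constraint $\sum_{i\in I}(d_i-1)=3g-3$ becomes a coefficient extraction, and Lemma~\ref{lem:exact} gives
\begin{multline}\label{eq:integral}
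\tau(\s)=\bigl(1+O(n^{-1})\bigr)\frac{36^g\,8^m\,\Gamma(E-3)}{144\pi\,v!\,\Gamma(E')}\prod_{i=1}^k\ell_i\binom{2\ell_i}{\ell_i}\\
\times\int_0^1\mathrm dy\int_{-\pi}^\pi\frac{\mathrm d\vartheta}{2\pi}\,y^{2g-3}(1-y)^{E'-1}w^{3-3g}\,\D(y,w)\prod_{i=1}^mk_{\ell_i}(y,w),
\end{multline}
where $w=ze^{\mathrm i\vartheta}$ and $\D:=3g-3+\sum_{i=1}^m(x_i+1)(1-1/k_{\ell_i})$. By \eqref{eq:htilde}, near $(y_*,z)$ the integrand multiplied by $36^g8^m\prod_{i\leq k}\ell_i\binom{2\ell_i}{\ell_i}$ equals
\begin{equation}\label{eq:integrand}
e^{\varphi(y,w)}\,\frac{w^3\,\D(y,w)}{y^3(1-y)}\prod_{i=1}^k\tilde h_{\ell_i}(y,w).
\end{equation}
In a fixed complex neighbourhood of $(y_*,z)$ we have $\tilde h_\ell=1+O(e^{-c\ell})$, so the derivatives of $\tilde h_\ell$ are $O(e^{-c\ell})$. Also, $\tilde h_\ell(y_*,z)=h_\ell(z)\geq\sqrt z$.

\medskip

\noindent\textit{The central part.} Consider the box $|y-y_*|,|\vartheta|\leq n^{-1/2}\log n$. There is at most one short hole. Hence, in the box, the last product in \eqref{eq:integrand} is $(1+O(n^{-1/2}\log n))\prod_ih_{\ell_i}(z)$, and
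\[
\D=\tfrac32\chi+L+\tfrac32(v-\kappa)+O(n^{1/2}\log n).
\]
By Lemma~\ref{lem:saddle},
\[
\varphi(y,w)=\varphi(y_*,z)-\tfrac12A_1(y-y_*)^2-\tfrac12A_2\vartheta^2+\mathrm iA_3(y-y_*)\vartheta+O(n^{-1/2}\log^3n),
\]
where $A_1=-\partial_y^2\varphi$, $A_2=(w\partial_w)^2\varphi$ and $A_3=w\partial_w\partial_y\varphi$ are real, smooth and homogeneous of degree one in $\x$. Each term of $\varphi$ is concave in $y$, so $A_1\geq\chi$. Each term is convex in $\log w$, and the last one is strictly so because $k_0$ has positive coefficients. Thus $A_2\geq cn$. The Gaussian integral equals $2\pi(A_1A_2+A_3^2)^{-1/2}$. It is of order $1/n$, and so is the integral of the modulus. The box therefore contributes the Gaussian value, up to a factor $1+O(n^{-1/2}\log^3n)$.

\medskip

\noindent\textit{The tails.} For $y\in(0,1)$, the series $k_\ell$ and $k_\ell-1$ have nonnegative coefficients in $w$. The modulus of the integrand in \eqref{eq:integral} is thus at most
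\[
E\,e^{f(y)}\left|\frac{k_0(y,w)}{k_0(y,z)}\right|^{v-1},\qquad\text{where}\quad e^{f(y)}:=y^{2g-3}(1-y)^{E'-1}z^{3-3g}\prod_{i=1}^mk_{\ell_i}(y,z).
\]
The $k_\ell$ are affine in $y$, so $f''\leq-(2g-3)$ on $(0,1)$. By \eqref{eq:htilde} and Lemma~\ref{lem:saddle}, $f'(y_*)=O(1)$. The last factor is always at most $1$. For $y$ near $y_*$ it is at most $e^{-cn\vartheta^2}$, since the first two coefficients of $k_0(y,\cdot)$ are bounded away from zero. The relative contribution of the complement of the box is therefore $O(ne^{-c\log^2n})$.

\medskip

It remains to apply Stirling's formula to $\Gamma(E-3)/(v!\,\Gamma(E'))$. Its exponential part turns $e^{\varphi(y_*,z)}$ into $e^{\Phi(\x)}$. All the remaining factors, other than the $h_{\ell_i}(z)$, are smooth, positive and homogeneous functions of $\x$, and we call their product $\A$.
\end{proof}

\section{Peeling in high genus}

\subsection{The transition probabilities}

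\begin{Lem}\label{lem:sum}
For every $\x$ and every $\ell\geq1$,
\[
ab\,h_{\ell+1}+2\sum_{j=0}^{\ell-1}q_jh_{\ell-j}+\rho L=h_\ell .
\]
Hence $\Qb$ is a probability measure, and letting $\ell\to\infty$,
\begin{equation}\label{eq:HJ}
ab+2\sum_{j\geq0}q_j+\rho L=1 .
\end{equation}
\end{Lem}

\begin{proof}
Apply \eqref{eq:krikun} at $x/b$, recalling that $4R/b=1-z$, and multiply by \eqref{eq:H}:
\[
\Bigl(1-\frac{ab}x-2\sum_{j\geq0}q_jx^j\Bigr)\sum_{\ell\geq1}h_\ell x^\ell=\sqrt z\,\frac{R^{-1/2}x-ab}{1-x}.
\]
For $\ell\geq1$, the coefficient of $x^\ell$ on the right is $\sqrt z(R^{-1/2}-ab)$. By \eqref{eq:param} we have $ab=R^{-1/2}\kappa/(\kappa+2L)$, so this coefficient is $\rho L$.
\end{proof}

In the range of Theorem~\ref{thm:peeling}, $R$ is bounded away from $3$ and $4R/b$ is bounded away from $1$. The series $\sum_jb^{-j}Z_{j+1}(a)$ thus remains bounded when $a$ and $1/b$ are slightly increased. It follows that under $\Qb$, conditionally on the past,
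\begin{equation}\label{eq:tail}
\text{the next step cuts off a disc with $j+u\geq r$ with probability at most }Ce^{-cr}.
\end{equation}

\subsection{Proof of the peeling result}

\begin{proof}[Proof of Theorem~\ref{thm:peeling}]
An admissible step changes $\x$ by $O(\Lambda)$, and there is at most one short hole before and after it. As $t\Lambda=o(n)$, Proposition~\ref{prp:enum} applies to all the types $\s_0,\ldots,\s_t$ of the trajectory, with a smaller $\varepsilon$. Write $\Psi(\s):=\A e^\Phi\prod_ih_{\ell_i}(z)$. By \eqref{eq:P},
\[
\Pb(\omega)=\bigl(1+O(n^{-2/5})\bigr)\prod_{i=0}^{t-1}\frac{\Psi(\s_{i+1})}{\Psi(\s_i)}.
\]
By homogeneity and Lemma~\ref{lem:saddle}, the gradients of $\log\A$ and $z$ and the Hessian of $\Phi$ are $O(1/n)$. Using Lemma~\ref{lem:saddle} again, a step multiplies $\A e^\Phi$ by $ab$, $a^ub^{-j}$ or $\rho$ according to its kind, up to a factor $1+O(\Lambda^2/n)$. The long holes contribute a factor $1+O(n^{-10})$ to $\Psi$, and $\partial_z\log h_\ell$ is bounded uniformly in $\ell$. A junction produces only long holes. Therefore $\Psi(\s_{i+1})/\Psi(\s_i)$ is the probability given in Definition~\ref{def:Q}, up to a factor $1+O(\Lambda^2/n)$. Taking the product over $i$ proves the theorem.
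\end{proof}

\section{The critical window}

From now on we are in the setting of Theorem~\ref{thm:window}. The quantities $p_c$, $\alpha$ and $\sigma$ are evaluated at $g_n/n$, and converge to their values at $\theta$. We set
\[
\x_*:=(2g_n,\,n-2g_n,\,0),\qquad t_n:=(3n\sigma)^{2/3}.
\]
By \eqref{eq:pcbis} and \eqref{eq:param}, at $\x_*$ we have $\sqrt z=1-2p_c$, $R=3-2z=\alpha^{-2}$ and $ab=\alpha$. Moreover $E=3n/2$, so the identity $b/\rho=4E\sqrt{R/z}$ gives
\begin{equation}\label{eq:rho}
\rho=\frac{1-2p_c}{6n\alpha p_c(1-p_c)}=\frac1{3n\sigma^2}\qquad\text{at }\x_* .
\end{equation}

\subsection{Exploration process}

We start from a coloured triangulation with one hole of length $1$, called \textit{active}, all the other holes being white. A hole is \textit{mixed} if it consists of one black arc and one white arc.

\begin{Alg}\label{alg}
Repeat the following operations.
\begin{itemize}
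\item If the active hole is mixed, peel its edge whose left endpoint is black and whose right endpoint is white. Otherwise, peel its distinguished edge. Reveal the colours of the vertices that are discovered.
\item The hole produced by this step becomes active. After a split, take the mixed hole if there is one, and the left one otherwise.
\item If the active hole is now white and some other hole is black, make a black hole active instead. We call this a \textit{switch}.
\end{itemize}
\end{Alg}

By inspection of the three kinds of steps, the active hole is always mixed or monochromatic, and the other holes are monochromatic. We call a junction \textit{black} or \textit{white} according to the colour of its target. An inactive black hole can only be created by a black split, so there are no more switches than black junctions.

Just before step $t\geq0$, let $\x_t$ be the value of $\x$, let $B_t$ be the number of black vertices on all the holes, and let $A_t$ and $W_t$ be the numbers of black and white vertices on the active hole. We write $\F_t$ for the past. When $B_t>0$ the peeled edge has a black endpoint. Hence all the black boundary vertices belong to one cluster, the \textit{current cluster}, which is entirely revealed when $B$ returns to $0$. The revealed clusters are therefore those associated with the excursions of $B$, and those lying in the interior of a single disc.

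Let $\xi_t:=1$ if step $t$ is a vertex step revealing a black vertex, $\xi_t:=-j$ if it cuts off on the left a disc of perimeter $j+1$, and $\xi_t:=0$ otherwise. Under $\Qb$, set
\[
S_t:=\sum_{i<t}\xi_i,\qquad M_t:=\sum_{i<t}\bigl(\xi_i-\Eb[\xi_i\mid\F_i]\bigr),\qquad\delta(\x):=p_n\,ab-\sum_{j\geq0}jq_j .
\]
The conditional mean of $\xi_t$ is always $O(1)$. It is $\delta(\x_t)+O(n^{-10})$ when the active hole is long.

\bigskip

\noindent\textbf{The drift.} Let $f(a,b):=ab+2\sum_jb^{-j}Z_{j+1}(a)$. Let $\nu:=a\partial_af$ and $\mu:=b\partial_bf$, both evaluated at $\x_*$, and let $\uu:=(0,-\nu,\mu)$. By Definition~\ref{def:Q}, when the active hole is long,
\begin{equation}\label{eq:meanx}
\Eb[\x_{t+1}-\x_t\mid\F_t]=\uu+O\bigl(|\x_t-\x_*|/n\bigr).
\end{equation}

\begin{Lem}\label{lem:drift}
At $\x_*$, we have $\mu=\alpha-2\sum_jjq_j=\alpha(1-2p_c)>0$ and $\alpha p_c+\sum_jj^2q_j=\sigma^2$. Moreover, for $0\leq t\leq n^{0.7}$ and $|\mathbf r|\leq n^{0.7}$,
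\[
\delta(\x_*+t\uu+\mathbf r)=\alpha(p_n-p_c)-\frac t{3n}+O\Bigl(n^{-1/2}+\frac{|\mathbf r|}n\Bigr).
\]
\end{Lem}

\begin{proof}
With $a$, $b$ and $z$ taken at $\x_*$, formula \eqref{eq:krikun} gives
\[
f(a,be^x)=1+\alpha(e^x-1)\sqrt{1-(1-z)e^{-x}}.
\]
Differentiating once and twice at $x=0$, we get $\alpha-2\sum_jjq_j=\alpha\sqrt z$ and $\alpha+2\sum_jj^2q_j=\alpha/\sqrt z$. This proves the first two claims, and shows that $\delta(\x_*)=\alpha(p_n-p_c)$.

By Lemma~\ref{lem:saddle}, identity \eqref{eq:HJ} reads $f(e^{-\partial_v\Phi},e^{\partial_L\Phi})+\rho L=1$. Differentiating it at $\x_*$ with respect to $v$ and to $L$ yields
\[
-\nu\,\partial_v^2\Phi+\mu\,\partial_v\partial_L\Phi=0,\qquad-\nu\,\partial_v\partial_L\Phi+\mu\,\partial_L^2\Phi=-\rho .
\]
In other words, the derivatives of $\log a$ and $\log b$ along $\uu$ are $0$ and $-\rho$. The derivative of $\delta$ along $\uu$ is thus
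\[
-\rho\Bigl(\alpha p_n+\sum_jj^2q_j\Bigr)=-\frac1{3n}+O(n^{-4/3}),
\]
by \eqref{eq:rho}. The first and second derivatives of $\delta$ are $O(n^{-1})$ and $O(n^{-2})$, so Taylor's formula gives the result.
\end{proof}

\noindent\textbf{Reflection.} We now show that $B$ is close to the walk $S$ reflected at its minimum. Let $Y_t$ be determined by $\F_{t+1}$, with $|Y_t|\leq1+j+u$ for a disc step and $|Y_t|\leq1$ for the other steps. By \eqref{eq:tail}, truncation and Azuma's inequality, the following holds with overwhelming $\Qb$-probability:
\begin{equation}\label{eq:azuma}
\Bigl|\sum_{i=t}^{t+r-1}\bigl(Y_i-\Eb[Y_i\mid\F_i]\bigr)\Bigr|\leq\Lambda^{3/2}\sqrt r
\end{equation}
for all $t,r$ such that $t+r\leq n^{0.7}$ and the first $t+r$ steps are admissible.

\begin{Lem}\label{lem:reflect}
Assume that initially the inactive holes are white and long, and that $|\x_0-\x_*|\leq n^{0.71}$. Let $1\leq t_*\leq n^{0.7}$, and let $\zeta$ be the minimum of $t_*$ and of the first time at which $B>n^{0.36}$. With $\Qb$-probability $1-O(t_*\Lambda^4/n)$, the first $\zeta$ steps are admissible and the following hold.
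\begin{enumerate}
\item[(i)] All the holes are long at all times $t$ with $\Lambda^4\leq t\leq\zeta$.
\item[(ii)] There are at most $n^{0.08}$ times $t<\zeta$ such that $W_t\leq\Lambda$.
\item[(iii)] For $t\leq\zeta$, we have $|B_t-(S_t-\min_{i\leq t}S_i)|\leq n^{0.09}$. If $t<t'\leq\zeta$ and $B>0$ on $(t,t']$, then $|(B_{t'}-B_t)-(S_{t'}-S_t)|\leq n^{0.09}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We argue up to time $\zeta$ or up to the first non-admissible step, whichever comes first. Until then $|\x_t-\x_*|=o(n)$, so that $\delta(\x_t)=o(1)$, and each junction has conditional probability $O(1/n)$.

Call a split \textit{bad} if it creates a hole of length at most $\Lambda^4$, or if it is white and leaves at most $\Lambda^4$ white vertices on the new active hole. At each step, only $O(\Lambda^4)$ targets give a bad split. Outside an event of probability $O(t_*\Lambda^4/n)$, there is thus no bad split and, by \eqref{eq:tail}, no disc with $j+u>\Lambda$. Each step is a black junction with conditional probability $O(n^{-0.64})$. With overwhelming probability, there are therefore at most $n^{0.07}$ black junctions.

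Cut the time axis at splits and switches, and call the resulting intervals \textit{epochs}. We claim that with overwhelming probability, over any $r$ consecutive steps of an epoch,
\begin{equation}\label{eq:epoch}
\text{the length of the active hole and }W\text{ both increase by at least }\tfrac14\mu r-C\Lambda^3 .
\end{equation}
Let $Y_t$ and $Y'_t$ be the changes in the length of the active hole and in its number of black vertices if step $t$ is a vertex or disc step, and let $Y_t=Y'_t=0$ for a junction. A merge decreases neither $A$ nor $W$. Within an epoch, the length thus increases by at least $\sum Y_t$, and $W$ by at least $\sum(Y_t-Y'_t)$. Since $h_\ell$ is increasing in $\ell$,
\[
\Eb[Y_t\mid\F_t]\geq ab-2\sum_jjq_j\geq\tfrac34\mu,
\]
so $\sum Y_t\geq\frac34\mu r-\Lambda^{3/2}\sqrt r$ by \eqref{eq:azuma}. To bound $\sum Y'_t$, consider the last time of the interval at which $A\leq\Lambda$, if there is one. The terms up to this time, included, add up to at most $\Lambda+1$. Afterwards the hole is long and a left disc cannot exhaust the black arc, so $Y'_t\leq\xi_t$. Applying \eqref{eq:azuma} to $\xi$, we get $\sum Y'_t\leq\Lambda+1+o(r)+\Lambda^{3/2}\sqrt r$. This proves \eqref{eq:epoch}.

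Every epoch but the first starts from a hole created by a split, whose length exceeds $\Lambda^4$. By \eqref{eq:epoch}, this hole stays long until the end of the epoch. The first epoch can only end with a split, since until then there is no inactive black hole. Hence the only hole that can be short is the active one, during the first $C\Lambda^3$ steps. This proves admissibility and (i).

An epoch that starts with a white split has $W>\Lambda$ throughout. There are at most $1+2n^{0.07}$ other epochs, and each of them contains at most $C\Lambda^3$ times with $W\leq\Lambda$. This proves (ii).

Suppose that $W_t>\Lambda$, that step $t$ is not a black junction, and that it is not followed by a switch. Then a right disc removes only white vertices. A left disc removes $\min(j,A_t)$ black vertices, and $j\geq A_t$ forces $A_t=B_t$, because there is no switch. In all cases,
\[
B_{t+1}=(B_t+\xi_t)_+ .
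\]
There are at most $2n^{0.08}$ other steps, and each causes an error $O(\Lambda)$ in this recursion. Since $B_0\leq1$ and $x\mapsto(x+\xi_t)_+$ is $1$-Lipschitz, (iii) follows.
\end{proof}

\subsection{Distribution of the revealed clusters}\label{sec:revealed}

We run Algorithm~\ref{alg} for $t_*=\lfloor n^{0.7}\rfloor$ steps from the type $(g_n,n+1-2g_n;1)$. Throughout this subsection we work under $\Qb$.

\begin{Prop}\label{prp:walk}
W.h.p., we have $\zeta=t_*$, the process $B$ vanishes somewhere in $[t_*/2,t_*]$, and for all $t\leq t_*$,
\begin{equation}\label{eq:fluid}
\x_t=\x_*+t\uu+O(n^{0.41}),\qquad S_t=M_t+\alpha(p_n-p_c)\,t-\frac{t^2}{6n}+O(n^{0.2}).
\end{equation}
Rescale time by $t_n$ and space by $\sigma\sqrt{t_n}$. Then, on compact time intervals, the pair $(S,B)$, the excursion intervals of $B$ and the times of black junctions converge jointly in distribution to $(\beta^\lambda,X)$, the excursion intervals of $X$ and the marks.
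\end{Prop}

\begin{proof}
Work on the events of Lemma~\ref{lem:reflect} and \eqref{eq:azuma}, and let $t\leq\zeta$. We have $|\x_t-\x_*|=O(\Lambda n^{0.7})$, so \eqref{eq:meanx}, (i) and \eqref{eq:azuma} give the first estimate in \eqref{eq:fluid}. Lemma~\ref{lem:drift} then gives the second. It follows that $S$ increases by at most $C\Lambda^{3/2}n^{0.35}$ over any interval. By (iii), $B_\zeta<n^{0.36}$ and thus $\zeta=t_*$. Over $[t_*/2,t_*]$ the walk $S$ decreases by at least $cn^{0.4}$, so $B$ must vanish there, again by (iii).

The increments of $M$ have uniformly exponential tails. By Lemma~\ref{lem:drift}, their conditional variances are $\sigma^2+o(1)$ after time $\Lambda^4$. The martingale central limit theorem shows that the rescaled $M$ converges to $\beta$. The definitions of $c_1$ and $t_n$ give
\[
\frac{\alpha(p_n-p_c)\,t_n}{\sigma\sqrt{t_n}}\longrightarrow\lambda,\qquad\frac{t_n^2}{6n\,\sigma\sqrt{t_n}}=\frac12 .
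\]
Hence the rescaled $S$ converges to $\beta^\lambda$, and by (iii) the rescaled $B$ converges to $X$.

We may build the chain from independent uniform variables $U_t$, step $t$ being a black junction when $U_t\leq\rho B_t/h_\ell$. The points $(t/t_n,t_nU_t)$ converge to a Poisson process of unit intensity. This process and $\beta$ have independent increments with respect to a common filtration, so they are independent. By \eqref{eq:rho}, $t_n\rho B_t/h_\ell=(1+o(1))B_t/(\sigma\sqrt{t_n})$ after time $\Lambda^4$. This gives the convergence of the black junctions to the marks.

By Skorokhod's theorem, we may assume that these convergences are almost sure. The law of $\beta^\lambda$ is locally equivalent to that of $\beta$, so $X-\beta^\lambda$ is non-constant in every neighbourhood of a zero of $X$. By the second part of (iii), $B$ vanishes in such a neighbourhood for $n$ large. On a compact interval where $X>0$, we have $B>0$ for $n$ large. The zero sets therefore converge in the local Hausdorff sense, and so the excursion intervals converge.
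\end{proof}

In particular, for every fixed $s>0$, the numbers of black junctions and of switches before time $st_n$ are tight.

\bigskip

\noindent\textbf{Sizes.} For a disc $D$ with perimeter $j(D)+1$ and $u(D)$ inner vertices, let $\mathfrak n(D)$ be the expected number of inner vertices joined to the boundary by a black path, when the boundary is black and $p=p_c(\theta)$. We define
\begin{equation}\label{eq:m}
\m:=\alpha p_c+\sum_Da^{u(D)}b^{-j(D)}\mathfrak n(D),\qquad a=\alpha^3p_c(1-p_c),\quad b=\alpha/a,
\end{equation}
where in this formula $p_c$ and $\alpha$ are evaluated at $\theta$. The series converges by \eqref{eq:tail}. Let $V_t$ be the number of vertices that step $t$ adds to the current cluster, including the first vertex of a new cluster.

\begin{Lem}\label{lem:size}
For every $s>0$, $\ t_n^{-1}\max_{t\leq st_n}\bigl|\sum_{i<t}V_i-\m t\bigr|\to0$ in probability.
\end{Lem}

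\begin{proof}
Define $V'_t$ in the same way as $V_t$, but as if left discs had a black boundary and right discs a white boundary. After time $\Lambda^4$ we have $\Eb[V'_t\mid\F_t]=\m+o(1)$, by \eqref{eq:tail} and dominated convergence. So the statement holds for $V'$, by \eqref{eq:azuma}.

We have $V_t=V'_t$ as soon as $A_t>\Lambda$ and $W_t>\Lambda$, and in any case $\Eb[|V_t-V'_t|\mid\F_t]\leq C$. By \eqref{eq:azuma} and (ii), it suffices to show that the number of times $t\leq st_n$ with $A_t\leq\Lambda$ is $o(t_n)$ in probability. The difference $B_t-A_t$ changes only at black junctions and switches, so it takes a tight number of values. When $A_t\leq\Lambda$, $B_t$ is within $\Lambda$ of one of these values. The occupation measure of $X$ on $[0,s]$ a.s.\ has no atom, so the claim follows from Proposition~\ref{prp:walk}.
\end{proof}

\noindent\textbf{Surplus.} Among the many junctions, only the black ones affect the topology of the hulls.

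\begin{Lem}\label{lem:surplus}
Let $s>0$. W.h.p., the surplus of every cluster explored between times $\Lambda^5$ and $st_n$ is the number of black junctions in the associated excursion of $B$.
\end{Lem}

\begin{proof}
Before time $st_n$ we have $L=O(n^{2/3})$ by \eqref{eq:fluid}, so a step is a junction with conditional probability $O(n^{-1/3})$. The number of switches is tight. Hence w.h.p.\ no junction occurs in the $\Lambda^5$ steps that follow time $0$ or a switch. By \eqref{eq:epoch}, $W>\Lambda^4$ at the end of such a period, unless another switch has occurred. White splits leave $W>\Lambda^4$, while black splits preserve $W$ and their number is tight. By \eqref{eq:epoch} again, w.h.p.\ $W\leq\Lambda$ can only happen during these periods.

We follow the hull of the revealed part of the current cluster, which starts as a point. The face that contains the interior of the unexplored region has positive genus, so it is never a disc. The first Betti number of the hull is therefore one minus its Euler characteristic. We examine how each step changes this characteristic.
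\begin{itemize}
\item A vertex step adds nothing, or a pendant edge, or a triangle attached along one side. A white junction adds nothing. The characteristic is unchanged.
\item A black junction adds one edge if the active hole is mixed, and two edges and a triangular face if it is black. No other face is created, because the unexplored region remains connected. The characteristic decreases by one.
\item Consider a disc step that does not turn a mixed hole into a black one. The triangle and the disc together form a planar region whose black boundary vertices form a single arc of the hole. A planar graph is attached along this arc, and the faces it creates are discs. The characteristic is unchanged.
\item A disc step that turns a mixed hole into a black one requires $W\leq\Lambda$. It thus occurs after a switch, with no junction in between. The region revealed since that switch is a collar, possibly pinched, between two black cycles. The part of the cluster in this collar is connected, so its faces there are discs. The hull is then the hull at the time of the switch together with the collar, and has the same characteristic.
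\end{itemize}
Summing over the excursion proves the lemma.
\end{proof}

\subsection{Proof of the critical window result}

It remains to show that all the large clusters are found within time $O(t_n)$. Let $t_1$ be the first zero of $B$ after time $t_*/2$ in the exploration of Section~\ref{sec:revealed}. By Lemma~\ref{lem:reflect}, Proposition~\ref{prp:walk} and Remark~\ref{rk:transfer}, the laws of this exploration under $\Pb$ and $\Qb$ are at total variation distance $o(1)$. The results of Section~\ref{sec:revealed} therefore apply to $T_{n,g_n}$.

\begin{Lem}\label{lem:late}
For every $\varepsilon>0$, the probability that an excursion of $B$ starting in $[st_n,t_1)$ reveals a cluster larger than $\varepsilon t_n$ tends to $0$, as $n\to\infty$ and then $s\to\infty$.
\end{Lem}

\begin{proof}
We may work under $\Qb$. Since $\Eb[V_t\mid\F_t]\leq C$, \eqref{eq:azuma} shows that an excursion of length $r$ reveals a cluster of size at most $Cr+o(t_n)$. Up to changing $\varepsilon$, it is enough to exclude excursions longer than $r:=\lfloor\varepsilon t_n\rfloor$, with $\varepsilon<1$.

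Suppose that such an excursion starts at a time $t\in[it_n,(i+1)t_n)$. By (iii), $S_{t+r}-S_t\geq-n^{0.09}$. If $i\geq4|\lambda|+4$, then \eqref{eq:fluid} forces
\[
M_{t+r}-M_t\geq\tfrac12\,\varepsilon\,i\,\sigma\sqrt{t_n}.
\]
By Doob's inequality, the oscillation of $M$ on $[it_n,(i+2)t_n]$ is that large with probability at most $C(\varepsilon i)^{-2}$. We conclude by summing over $i\geq\lfloor s\rfloor$.
\end{proof}

\begin{Lem}\label{lem:unexplored}
W.h.p.\ under $\Pb$, the region that is unexplored at time $t_1$ contains no cluster larger than $n^{0.66}$.
\end{Lem}

\begin{proof}
Condition on the exploration up to time $t_1$. We may assume that $t_1\leq t_*$, that \eqref{eq:fluid} holds at time $t_1$, and that the holes are long. The unexplored region is then uniform of some type $\s=(g,v;\ell_1,\ldots,\ell_k)$, with white holes and independent colours inside.

Let $\s^+:=(g,v-1;\ell_1,\ldots,\ell_k,1)$. Consider a uniform triangulation of type $\s^+$ whose first $k$ holes are white, the other vertices being coloured independently. Let $\pi_n$ be the probability that the vertex of its last hole lies in a cluster larger than $n^{0.66}$. By the root transformation, triangulations of type $\s^+$ are in bijection with triangulations of type $\s$ with an oriented edge starting at an inner vertex. There are $O(n)$ such edges, and at least one for each inner vertex. Hence the expected number of unexplored vertices in clusters larger than $n^{0.66}$ is at most $Cn\pi_n$.

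To bound $\pi_n$, we run Algorithm~\ref{alg} from $\s^+$ for $t'_*=\lfloor n^{0.65}\rfloor$ steps, first under $\Qb$. As long as the steps are admissible, $\x$ stays within $O(\Lambda n^{0.65})$ of $\x_*+t_1\uu$. Since $t_1\geq t_*/2$, Lemma~\ref{lem:drift} gives $\delta(\x)\leq-n^{-0.3}/7$. By Lemma~\ref{lem:reflect} and \eqref{eq:azuma}, with $\Qb$-probability $1-O(\Lambda^4n^{-0.35})$,
\[
S_{t+r}-S_t\leq-\tfrac17n^{-0.3}r+\Lambda^{3/2}\sqrt r+C\Lambda^4\qquad\text{for all }t+r\leq\zeta .
\]
By (iii), $B$ then stays below $n^{0.36}$, so that $\zeta=t'_*$. Moreover $S_{t'_*}\leq-n^{0.35}/8$, so $B$ vanishes by time $t'_*$. On this event, the cluster of the starting vertex has at most $1+\Lambda t'_*<n^{0.66}$ vertices. By Remark~\ref{rk:transfer},
\[
\pi_n=O\bigl(\Lambda^4n^{-0.35}+n^{-2/5}\bigr).
\]
By Markov's inequality, the probability that there is an unexplored cluster larger than $n^{0.66}$ is at most $Cn^{0.34}\pi_n$, which tends to $0$.
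\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Every cluster of $T_{n,g_n}$ is associated with an excursion of $B$ before time $t_1$, or lies inside a disc cut off before that time, or lies in the region that is unexplored at time $t_1$. W.h.p., the clusters of the second kind have at most $\Lambda$ vertices, and those of the third kind have at most $n^{0.66}=o(n^{2/3})$ vertices by Lemma~\ref{lem:unexplored}.

Fix $s>0$. By Proposition~\ref{prp:walk} and Lemmas~\ref{lem:size} and~\ref{lem:surplus}, the sizes divided by $\m t_n$ and the surpluses of the largest clusters whose exploration starts before time $st_n$ converge in distribution. The limit consists of the lengths and numbers of marks of the longest excursions of $X$ that start before time $s$. These lengths are a.s.\ distinct, by local equivalence with Brownian motion, so the ranking passes to the limit. Lemma~\ref{lem:late} allows us to let $s\to\infty$. Since $\m t_n\sim c_2n^{2/3}$, the theorem follows.
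\end{proof}

\section{Scaling limits and perspectives}

Theorem~\ref{thm:window} identifies the sizes and the topology of the critical clusters, but not their metric structure. We expect that, with their graph distance divided by a constant times $n^{1/3}$, they converge to the continuum random graphs of~\cite{ABG}. A proof would require a law of large numbers for distances along the black boundary, and should account for the order in which Algorithm~\ref{alg} visits the cycles.

Our estimates require the genus to be linear in $n$, and the following discussion is only heuristic. As $\theta\to0$, equation \eqref{eq:pcbis} gives $1-2p_c\sim(15\theta)^{1/4}$, so that $t_n$ is of order $n^{3/4}g^{-1/12}$. The planar exponents of~\cite{BCM} suggest that $\m$ is of order $\theta^{-1/8}$. We conjecture that the limit in Theorem~\ref{thm:window} persists whenever $1\ll g\ll n$, with largest clusters of order
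\[
n^{7/8}g^{-5/24}.
\]
This would interpolate between the planar scale $n^{7/8}$ and the scale $n^{2/3}$ obtained here.

\begin{thebibliography}{99}

\bibitem{ABG} L.~Addario-Berry, N.~Broutin and C.~Goldschmidt. The continuum limit of critical random graphs. \textit{Probab. Theory Related Fields} 152 (2012).

\bibitem{Agg} A.~Aggarwal. Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials. \textit{Invent. Math.} 226 (2021).

\bibitem{Ald} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \textit{Ann. Probab.} 25 (1997).

\bibitem{Ang} O.~Angel. Growth and percolation on the uniform infinite planar triangulation. \textit{Geom. Funct. Anal.} 13 (2003).

\bibitem{AC} O.~Angel and N.~Curien. Percolations on random maps I: half-plane models. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).

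\bibitem{AR} O.~Angel and G.~Ray. Classification of half-planar maps. \textit{Ann. Probab.} 43 (2015).

\bibitem{BCM} O.~Bernardi, N.~Curien and G.~Miermont. A Boltzmann approach to percolation on random triangulations. \textit{Canad. J. Math.} 71 (2019).

\bibitem{BCG} G.~Borot, S.~Charbonnier and E.~Garcia-Failde. Topological recursion for fully simple maps from ciliated maps. arXiv:2106.09002.

\bibitem{Bud} T.~Budzinski. The hyperbolic Brownian plane. \textit{Probab. Theory Related Fields} 171 (2018).

\bibitem{BCL} T.~Budzinski, G.~Chapuy and B.~Louf. Distances and isoperimetric inequalities in random triangulations of high genus. arXiv preprint (2023).

\bibitem{BL} T.~Budzinski and B.~Louf. Local limits of uniform triangulations in high genus. \textit{Invent. Math.} 223 (2021).

\bibitem{Cur} N.~Curien. Planar stochastic hyperbolic triangulations. \textit{Probab. Theory Related Fields} 165 (2016).

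\bibitem{CK} N.~Curien and I.~Kortchemski. Percolation on random triangulations and stable looptrees. \textit{Probab. Theory Related Fields} 163 (2015).

\bibitem{GYZ} J.~Guo, D.~Yang and D.~Zagier. On uniform large genus asymptotics of Witten's intersection numbers. arXiv:2603.15233.

\bibitem{IZ} C.~Itzykson and J.-B.~Zuber. Combinatorics of the modular group II: the Kontsevich integrals. \textit{Internat. J. Modern Phys. A} 7 (1992).

\bibitem{Kon} M.~Kontsevich. Intersection theory on the moduli space of curves and the matrix Airy function. \textit{Comm. Math. Phys.} 147 (1992).

\bibitem{Kri} M.~Krikun. Explicit enumeration of triangulations with multiple boundaries. \textit{Electron. J. Combin.} 14 (2007).

\bibitem{Lio1} T.~Lions. Local limits of uniform triangulations with boundaries in high genus. arXiv:2603.05491.

\bibitem{Lio2} T.~Lions. Typical distances in high-genus triangulations. arXiv:2606.27357.

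\bibitem{NP} A.~Nachmias and Y.~Peres. Critical percolation on random regular graphs. \textit{Random Structures Algorithms} 36 (2010).

\bibitem{Ray} G.~Ray. Geometry and percolation on half planar triangulations. \textit{Electron. J. Probab.} 19 (2014).

\bibitem{Ric} L.~Richier. The incipient infinite cluster of the uniform infinite half-planar triangulation. arXiv:1704.01561.

\bibitem{Wang} Q.~Wang, Z.~Li, B.~Qiu, S.~Wang, Y.~Zhong, K.~Chen and R.~Xia. Uniform large-genus asymptotics of Weil--Petersson volumes and phase transitions of random hyperbolic surfaces. arXiv:2610.35492.

\end{thebibliography}

\end{document}
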